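\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{lemma}{Lemma}
\newtheorem{propo}{Proposition}
\newtheorem{theor}{Theorem}
\newtheorem{defin}{Definition}
\newtheorem{remar}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}

\title{Lanford's theorem in an arbitrary container,\\ and the mechanical origin of diffuse reflection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the Boltzmann equation from the deterministic motion of hard spheres in a container of any shape, with specular reflection. The container may depend on the diameter $\eps$ of the spheres, and may be rough at the scale $\eps$. On Lanford's time interval, the error is bounded by a power of $\lambda(\rho)+\eps/\rho^2$, where $\lambda(\rho)$ measures the rays which meet the wall within a distance $\rho$. No other feature of the geometry enters. It follows that a microscopically rough specular wall produces a random boundary condition for the Boltzmann equation. Knudsen's cosine law, and its mixtures with specular reflection, are obtained in this way in every dimension and in every smooth bounded domain.\\
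Two arguments replace the usual geometrical study of the recollisions: a counting argument for stationary processes, and a change of speed along a whole branch of the collision tree.
\end{abstract}

\tableofcontents

\section{Introduction}

In 1879, Maxwell added to the kinetic theory of gases a rule for the encounter of a molecule with a solid: the molecule is either reflected as by a mirror, or sent back in a random direction \cite{Max}. He postulated this rule after trying to compute it for a wall made of fixed elastic spheres. Random reflection laws, and Knudsen's cosine law in particular, have since become the standard boundary conditions for the Boltzmann equation. They raise the same question as the equation itself: do they follow from deterministic, reversible mechanics?

For the equation, the answer was given by Lanford \cite{Lan} on a short time interval. His argument is qualitative, and is presented for a fixed regular vessel in \cite{Spo,CIP}. Gallagher, Saint-Raymond and Texier \cite{GSRT} made it quantitative in the whole space. They left general domains open, expecting that the theory of billiards would be needed \cite[Section 15.3]{GSRT}. Dolmaire \cite{Dol} treated the half-space with a flat specular wall, and Le Bihan \cite{LeB} a box whose walls are assumed to reflect at random. Without boundary, the time restriction has been removed by Deng, Hani and Ma \cite{DHM} (see also \cite{BGSS,DJW}), and singular data are studied in \cite{Qi}.

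For the boundary condition, the known results concern a single particle. A rough mirror acts on it, in the limit, as a random reflector: see Babovsky \cite{Bab}, Feres \cite{Fer}, Plakhov \cite{Pla}, and Angel, Burdzy and Sheffield \cite{ABS}.

The present work answers the question for the interacting gas and a rigid wall. We first state the results informally.

\begin{theor}[Lanford's theorem with a rough wall]\label{th:informal}
Consider hard spheres of diameter $\eps$ in the Boltzmann--Grad limit, reflected specularly at the boundary of a container $\Omega_\eps$. Assume that they are initially independent up to the exclusion, with a density bounded by a Gaussian. There is a time $T>0$, depending only on the dimension and on the Gaussian bound, such that the following holds on $[0,T]$.
\begin{enumerate}
\item Whatever the shape of $\Omega_\eps$, the gas follows the Boltzmann equation in $\Omega_\eps$, provided that most rays travel much farther than $\sqrt\eps$ before meeting the wall.
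\item Let $\Omega_\eps$ be a half-space with a periodic wall which is shrunk at any rate, for instance a layer of fixed spheres of diameter $\eps$. Then the gas converges to the solution of the Boltzmann equation with the random reflection law given by the billiard in one period.
\item For every smooth bounded domain $\Omega$ and every $\alpha\in[0,1]$, there are containers $\Omega_\eps\to\Omega$ for which the limiting reflection follows the cosine law with probability $\alpha$, and is specular with probability $1-\alpha$.
\end{enumerate}
\end{theor}

The precise statements are Theorems \ref{th:main}--\ref{th:maxwell}. To our knowledge, a diffuse boundary condition for the nonlinear Boltzmann equation had not been derived before from deterministic dynamics.

The second point cannot be obtained by combining the results quoted above. An atomic wall is rough at the very scale $\eps$ at which the collisions are decided. A displacement of size $\eps$ changes the direction of a reflected particle completely, so the BBGKY and Boltzmann pseudo-trajectories, whose closeness is the basis of \cite{Lan,GSRT,Dol}, are far apart. Nothing is known either about the way such a wall refocuses two particles. Our proof therefore uses only three properties of the billiard flow: it preserves the Lebesgue measure, it preserves the speed, and its orbits do not depend on the speed.

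Two restrictions remain. The time $T$ is a fraction of the mean free time, as in \cite{Lan,Dol,LeB}. Moreover a rigid wall exchanges no energy with the gas, so our reflection laws preserve the speed, and we do not obtain thermal accommodation.

\section{From the dynamics of the particles to the BBGKY hierarchy}

\subsection{The containers and the hard sphere dynamics}

The dimension $d\geq2$ is fixed.

\begin{defin}[Container]
A \emph{container} is an open set $\Omega\subset\R^d$ whose boundary is a locally finite union of compact pieces of smooth hypersurfaces, meeting along their edges. It is the region available to the centres of the spheres. For $0<\rho\leq1$ we set
\[
\lambda_\Omega(\rho)=\sup_B\int_{B\cap\Omega}\int_{\Sp^{d-1}}\1\{[x,x+\rho\theta]\not\subset\Omega\}\dd\theta\dd x ,
\]
where $B$ runs over the unit balls of $\R^d$.
\end{defin}

If the area of $\partial\Omega$ in unit balls is bounded, then $\lambda_\Omega(\rho)\leq C\rho$. If $\Omega$ coincides with a half-space, or with a fixed smooth bounded domain, outside a $\delta$-neighbourhood of the boundary of the latter, then $\lambda_\Omega(\rho)\leq C(\rho+\delta)$, however complicated the wall may be.

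\paragraph*{One particle.} We denote by $\Phi_\sigma$ the billiard flow on $\Omega\times\R^d$, and we set $\Phi_\sigma=\mathrm{id}$ on $\Omega^c\times\R^d$. This flow preserves the Lebesgue measure and the speed. It is \emph{homogeneous}: multiplying the velocity by $r>0$ gives the same curve, travelled $r$ times faster.

\paragraph*{Several particles.} Let $\mathcal D_N$ be the set of configurations $Z_N=(z_1,\dots,z_N)$, $z_i=(x_i,v_i)\in\Omega\times\R^d$, such that $|x_i-x_j|\geq\eps$ for $i\neq j$. Each particle follows $\Phi$ until it touches another one in a direction $\omega\in\Sp^{d-1}$. The two velocities $v,v_*$ then become
\[
v'=v+\big(\omega\cdot(v_*-v)\big)\omega,\qquad v_*'=v_*-\big(\omega\cdot(v_*-v)\big)\omega .
\]
This is a billiard in $\mathcal D_N$. It is defined for all times and almost all initial data, and it preserves the Lebesgue measure and the energy (\cite{Ale}, \cite[Chapter 6]{CFS}).

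\subsection{The statistical description of the gas}

We fix $A,\beta>0$. The initial density $f_0$ is any measurable function, vanishing for $x\notin\Omega$ and for large $|x|$, such that
\begin{equation}\label{eq:data}
0\leq f_0(x,v)\leq Ae^{-\beta|v|^2}.
\end{equation}
Unless stated otherwise, the constants $C,c>0$ depend only on $d,A,\beta$. In the Boltzmann--Grad scaling $\mu=\eps^{1-d}$, the initial configuration has the grand canonical law
\begin{equation}\label{eq:law}
\frac1{\mathcal Z}\,\frac{\mu^N}{N!}\,\1_{\mathcal D_N}\,f_0^{\otimes N}\dd Z_N,\qquad N\geq0 .
\end{equation}
This is the only randomness in the system. The correlation functions $F_s$ are defined by
\[
\E\sum_{i_1,\dots,i_s\ \mathrm{distinct}}\varphi\big(z_{i_1}(t),\dots,z_{i_s}(t)\big)=\mu^s\int F_s(t)\,\varphi\dd Z_s ,
\]
and they vanish outside $\mathcal D_s$.

We write $b=b(v,v_*,\omega)=(\omega\cdot(v_*-v))_+$. Given $Z_s$, an index $i$ and \emph{adjunction parameters} $(\omega,v_*)$, we define two configurations of $s+1$ particles. In $Z_s^{i,+}$, the particle $z_i$ is replaced by the pair $(x_i,v_i')$, $(x_i+\eps\omega,v_*')$. In $Z_s^{i,-}$, it is replaced by the pair $(x_i,v_i)$, $(x_i-\eps\omega,v_*)$. The collision operator is
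\[
\mathcal C_sG(Z_s)=\sum_{i=1}^s\int b(v_i,v_*,\omega)\big[G(Z_s^{i,+})-G(Z_s^{i,-})\big]\dd\omega\dd v_* .
\]

\begin{propo}[The BBGKY hierarchy]\label{pr:bbgky}
Restrict the law \eqref{eq:law} to $\{N\leq n\}$. Its correlation functions have versions which are absolutely continuous along almost every trajectory of $s$ spheres, also across the collisions, and which satisfy there
\begin{equation}\label{eq:bbgky}
\frac{\mathrm d}{\mathrm dt}F_s=\mathcal C_sF_{s+1}.
\end{equation}
The values of $F_{s+1}$ at contact are those taken along the trajectories of $s+1$ spheres.
\end{propo}

This is the classical integrated form of the hierarchy, see \cite{IP,CIP,Sim}. The shape of $\Omega$ plays no role in it. Indeed, weight the $s$-tuples of the gas by a bounded function which is constant along the flow of $s$ spheres. The total weight changes only when a member of a tuple collides with another particle. By Liouville's theorem, these collisions are distributed according to $\mu^{s+1}F_{s+1}$ times the flux measure $\eps^{d-1}b\dd t\dd Z_s\dd\omega\dd v_*$. The same Jacobian shows that a null set of trajectories of $s+1$ spheres corresponds to a null set of parameters $(t,Z_s,\omega,v_*)$. We disregard such sets from now on.

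\section{The functional setting}

\subsection{A Gaussian majorant}

We use a Gaussian whose temperature increases with time, as in \cite{KS,GSRT}. Let
\[
M(v)=Ae^{1-\beta|v|^2/2},\qquad \nu(v)=\int b\,M(v_*)\dd\omega\dd v_*\leq C(1+|v|).
\]
Choose $\kappa\geq1$ such that $8\nu(v)\leq\kappa(1+|v|^2)$, and set
\[
T=\frac{\min(1,\beta/2)}{\kappa},\qquad \bar f(t,v)=Ae^{-\beta|v|^2+\kappa t(1+|v|^2)} .
\]
Then $T\leq1$, and $\bar f\leq M$ on $[0,T]$.

\begin{propo}[A priori bounds]\label{pr:apriori}
On $[0,T]$, the correlation functions of \eqref{eq:law} satisfy \eqref{eq:bbgky}, and $0\leq F_s\leq\bar f^{\otimes s}$ along almost every trajectory. Moreover
\begin{equation}\label{eq:initial}
(1-Cs\eps)f_0^{\otimes s}\leq F_s(0)\leq f_0^{\otimes s}\qquad\text{on }\mathcal D_s .
\end{equation}
\end{propo}

\begin{proof}
On $\mathcal D_s$, the function $F_s(0)$ equals $f_0^{\otimes s}$ times the probability that no centre lies within distance $\eps$ of $x_1,\dots,x_s$. This gives the upper bound in \eqref{eq:initial}. The mean number of such centres is then at most $Cs\mu\eps^d$, which gives the lower bound.

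Restrict the law to $\{N\leq n\}$, and argue by downward induction on $s$, starting from $F_{n+1}=0$. If $F_{s+1}\leq\bar f^{\otimes(s+1)}$, we drop the loss term and use the conservation of energy:
\[
\mathcal C_sF_{s+1}\leq\sum_i\nu(v_i)\,\bar f^{\otimes s}\leq\partial_t\bar f^{\otimes s}.
\]
Since $\bar f^{\otimes s}$ depends only on the time and on the total energy, it follows that $F_s\leq\bar f^{\otimes s}$. We conclude by letting $n\to\infty$, by monotone convergence.
\end{proof}

\subsection{Existence and uniqueness for the Boltzmann equation}

We need a formulation which covers the specular and the random boundary conditions at once.

\begin{defin}[Knudsen process]
A \emph{Knudsen process} in an open set $\Omega$ is a measurable family of right-continuous processes $Z_\sigma=(X_\sigma,V_\sigma)$, $\sigma\geq0$, indexed by their starting point $z=(x,v)\in\Omega\times\R^d$. We require that $|V_\sigma|=|v|$, that $|X_\sigma-x|\leq\sigma|v|$, and that $Z_\sigma$ be distributed according to the Lebesgue measure on $\Omega\times\R^d$ when $z$ is.
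\end{defin}

Such a process describes the past of a molecule which meets no other one. It need not be Markov. Let $Q(f)=Q^+(f)-\nu_ff$, where
\[
Q^+(f)=\int b\,f(v')f(v_*')\dd\omega\dd v_*,\qquad \nu_f=\int b\,f(v_*)\dd\omega\dd v_* .
\]
The \emph{Boltzmann equation along $Z$} is
\begin{equation}\label{eq:B}
f(t,z)=\E_z\Big[f_0(Z_t)e^{-I_t}+\int_0^tQ^+(f)(t-\sigma,Z_\sigma)e^{-I_\sigma}\dd\sigma\Big],\qquad I_\sigma=\int_0^\sigma\nu_f(t-r,Z_r)\dd r .
\end{equation}
For $Z_\sigma=\Phi_{-\sigma}(z)$, it says that $\frac{\mathrm d}{\mathrm dt}f=Q(f)$ along the billiard flow. We then call $f$ the \emph{solution in the container $\Omega$}. If $Z$ is reflected at random, \eqref{eq:B} is the mild form of $\partial_tf+v\cdot\nabla_xf=Q(f)$ with the corresponding boundary condition. Solutions are extended by zero outside $[0,T]\times\Omega\times\R^d$.

\begin{propo}[Existence and uniqueness]\label{pr:exist}
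For every Knudsen process, \eqref{eq:B} has a unique solution on $[0,T]$ such that $0\leq f\leq\bar f$.
\end{propo}

\begin{proof}
Let $\mathcal Tf$ be the right-hand side of \eqref{eq:B}, and let $a=\kappa(1+|v|^2)$. Then $\nu\leq a/8$ and $\bar f(t-\sigma)=e^{-a\sigma}\bar f(t)$. If $0\leq f\leq\bar f$, we have $Q^+(f)\leq\nu\bar f$, hence $0\leq\mathcal Tf\leq\bar f$. If $g$ obeys the same bounds and $|f-g|\leq\delta\bar f$, then
\[
|\mathcal Tf-\mathcal Tg|\leq\delta\bar f\,\Big(\nu te^{-at}+\int_0^t(2\nu+\sigma\nu^2)e^{-a\sigma}\dd\sigma\Big)\leq\frac\delta2\,\bar f .
\]
So $\mathcal T$ is a contraction.
\end{proof}

\subsection{The regularity of the collision operator}

In a rough container, $f$ may oscillate at the scale $\eps$. The displacement $\eps\omega$ of the collision partner is nevertheless harmless. Let
\[
Q^\eps(f)(x,v)=\int b\,\big[f(x,v')f(x+\eps\omega,v_*')-f(x,v)f(x-\eps\omega,v_*)\big]\dd\omega\dd v_* .
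\]

\begin{propo}[Regularity, uniformly in the container]\label{pr:reg}
\leavevmode
\begin{enumerate}
\item Let $f$ be the solution in a container $\Omega$. For all $\eps,\rho\in(0,1]$ and every unit ball $B$,
\[
\|Q^\eps(f)-Q(f)\|_{L^1([0,T]\times B\times\R^d)}\leq C\big(\lambda_\Omega(\rho)+\rho+\eps/\rho\big)^c .
\]
\item Let $f_n$ be solutions in containers $\Omega_n$ such that
\begin{equation}\label{eq:tight}
\lim_{\rho\to0}\ \limsup_{n\to\infty}\ \lambda_{\Omega_n}(\rho)=0 .
\end{equation}
If $f_n$ converges to $f$ weakly-$*$ in $L^\infty$, then $\nu_{f_n}\to\nu_f$ and $Q^+(f_n)\to Q^+(f)$ in $L^1_{\rm loc}$.
\end{enumerate}
\end{propo}

The proof is given in Appendix \ref{ap:reg}. It adapts the averaging lemma of \cite{GLPS} and the smoothing property of the gain term \cite{Lio,BD}.

\section{The main result: a convergence which is uniform in the container}

\begin{theor}[Lanford's theorem in an arbitrary container]\label{th:main}
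There is $c>0$ depending only on $d,A,\beta$, and for each $s\geq1$ there is $C_s$ depending only on $s,d,A,\beta$, such that the following holds. Let $\Omega$ be any container, let $f_0$ satisfy \eqref{eq:data}, and let $f$ be the solution in $\Omega$. For all $\eps,\rho\in(0,1]$, all $t\in[0,T]$ and all unit balls $B_1,\dots,B_s$,
\begin{equation}\label{eq:main}
\int_{\prod_i(B_i\times\R^d)}\big|F_s(t)-f(t)^{\otimes s}\big|\dd Z_s\leq C_s\Big(\lambda_\Omega(\rho)+\frac{\eps}{\rho^2}\Big)^c .
\end{equation}
\end{theor}

\begin{remar}
For a fixed bounded container, the error is a power of $\eps$. Corners, cusps and focusing parts are allowed, and $f_0$ need not be continuous. For a half-space whose wall is modified arbitrarily in a layer of thickness $\delta$, the error is a power of $\eps+\delta$.
\end{remar}

\begin{remar}
In dimension $2$, the power of $\rho$ in \eqref{eq:main} cannot be lowered. Let $1/2<a'<a<1$. Fill the unit square with squares of side $\eps^{a'}$, separated by gaps of width $2\eps$, and let $\Omega$ be their union. Then $\lambda_\Omega(\eps^a)\to0$. The mean number of particles per square tends to zero, so almost all of them are alone and keep their speed. But if $f_0$ is a non-Maxwellian function of $|v|$, then $f$ solves the spatially homogeneous equation, which changes the distribution of the speeds.
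\end{remar}

The rest of this section proves Theorem \ref{th:main}. Replacing $\rho$ by $\min(\rho,\eps^{1/4})$, it suffices to bound the left-hand side of \eqref{eq:main} by a power of
\[
\eta=\lambda_\Omega(\rho)+\rho+\eps/\rho^2 ,
\]
and we may assume that $\eta$ is small. We set
\[
R=\big(c_0\log(1/\eta)\big)^{1/2}\geq1,\qquad \ell=\rho/R ,
\]
where $c_0$ will be fixed at the end. Note that $\eps\leq\eta$ and $\eps R\leq1$. We write $X\lesssim Y$ for $X\leq Ce^{CR}Y$, where $C$ may depend on $s$. This factor is $\eta^{-o(1)}$, and it absorbs all powers of $R$. Finally, $\mathfrak B$ is the union of the balls of radius $3R$ concentric with the $B_i$.

\subsection{The pseudo-trajectories as a branching process}

Let $b_R=b\,\1\{|v|^2+|v_*|^2\leq R^2\}$ and $\nu_R(v)=\int b_RM(v_*)\dd\omega\dd v_*\leq CR$.

Consider the following branching process, whose time $\sigma$ corresponds to the physical time $t-\sigma$. It starts from $s$ \emph{roots} $Z_s$, of speeds at most $R$. The particles follow $\Phi_{-\sigma}$ without interacting. For each index $i$ and each sign, the configuration $Z_n$ becomes $Z_n^{i,\pm}$ at the rate $b_R(v_i,v_*,\omega)M(v_*)\dd\omega\dd v_*$. The two particles which replace $z_i$ are its \emph{offspring}. All speeds remain at most $R$.

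Two particles \emph{meet} if they are at distance at most $\eps$, except for two offspring at the instant of their birth. We stop the process at the first time $\sigma_*$ at which one of the following happens: $\sigma=t$, a particle is born outside $\Omega$, a particle leaves $\mathfrak B$, or two particles meet. We say that the process \emph{fails} if it is stopped by one of the last two events, with all its particles in $\Omega$.

By Propositions \ref{pr:apriori} and \ref{pr:exist}, the functions
\[
u_n=|F_n-f^{\otimes n}|\,/\,\bar f^{\otimes n}
\]
take their values in $[0,1]$. They vanish if a particle is outside $\Omega$. We also set
\[
W=|Q^\eps(f)-Q(f)|/\bar f+2(\nu-\nu_R).
\]

\begin{lemma}[Comparison with the branching process]\label{le:compare}
Let $n(\sigma)$ be the number of particles at time $\sigma$. For almost every $Z_s$,
\begin{equation}\label{eq:compare}
u_s(t,Z_s)\leq\mathbb P(\text{failure})+C\eps\,\E\,n(\sigma_*)+\E\int_0^{\sigma_*}\sum_iW\big(t-\sigma,z_i(\sigma)\big)\dd\sigma .
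\end{equation}
\end{lemma}

\begin{proof}
As long as $n$ particles of $\Omega$ do not meet, their independent motion is the hard sphere motion. Along it,
\[
\frac{\mathrm d}{\mathrm dt}\big(F_n-f^{\otimes n}\big)=\mathcal C_n\big(F_{n+1}-f^{\otimes(n+1)}\big)+\sum_i\big(Q^\eps(f)-Q(f)\big)(z_i)\prod_{j\neq i}f(z_j).
\]
We divide by $\bar f^{\otimes n}$, whose logarithmic derivative is at least $2\sum_i\nu_R(v_i)$. We use $\bar f(v')\bar f(v_*')=\bar f(v)\bar f(v_*)$ and $\bar f(v_*)\leq M(v_*)$, and we bound $u_{n+1}$ by $1$ where $b\neq b_R$. This gives
\[
\frac{\mathrm d}{\mathrm dt}u_n\leq\sum_{i,\pm}\int b_R\,M(v_*)\big[u_{n+1}(Z_n^{i,\pm})-u_n(Z_n)\big]\dd\omega\dd v_*+\sum_iW(t,z_i).
\]
Hence $u_{n(\sigma)}(t-\sigma,Z(\sigma))+\int_0^\sigma\sum_iW$, stopped at $\sigma_*$, is a submartingale. At time $\sigma_*$, the first term is $0$ if a particle is born outside $\Omega$, and at most $1$ in case of failure. Otherwise $\sigma_*=t$, and it is at most $C\eps\,n(t)$ by \eqref{eq:initial}.
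\end{proof}

\paragraph*{Lines.} A \emph{line} is the path obtained by following a particle, and choosing one of the two offspring at each branching. We compare the lines with the Markov process $L=(X,V)$ on $\R^d\times\{|v|\leq R\}$ which follows $\Phi_{-\sigma}$, and jumps from $(x,v)$ to each of the four points
\begin{equation}\label{eq:jumps}
(x,v'),\qquad(x+\eps\omega,v_*'),\qquad(x,v),\qquad(x-\eps\omega,v_*)
\end{equation}
at the rate $b_RM(v_*)\dd\omega\dd v_*$. This process is not stopped. Outside $\Omega$ it moves only by jumps. It has two properties.

\begin{enumerate}
\item[(L1)] The mean sum of a nonnegative functional over the lines issued from a particle, up to a time $\sigma\leq1$, is $\lesssim$ its expectation for $L$. The same holds for the pairs of lines issued from two different particles, with two independent copies of $L$.
\item[(L2)] The measure $m=M(v)\1_{|v|\leq R}\dd x\dd v$ on $\R^{2d}$ is invariant for $L$.
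\end{enumerate}

For (L1), a path with prescribed jumps has the same weight in the two cases, except for the factors $\exp(-2\int\nu_R)$ and $\exp(-4\int\nu_R)$. For (L2), the flow preserves $m$. Each of the four maps \eqref{eq:jumps} sends the measure $b_RM(v)M(v_*)\dd x\dd v\dd\omega\dd v_*$ to $\nu_Rm$. This follows from a translation in $x$ and from the usual changes of variables $(v,v_*)\mapsto(v',v_*')$, $(v,v_*)\mapsto(v_*,v)$, $\omega\mapsto-\omega$. As the rates are bounded, $m$ is invariant.

\paragraph*{The contacts of two stationary lines.} Let $L=(X,V)$ and $L'=(X',V')$ be independent, each distributed according to $m$ at all times $\sigma\geq-1$. Consider the times at which $X'$ crosses the sphere of radius $\eps$ around $X$ by continuous motion, both points being in $\Omega$. Write $X'=X+\eps n$ and $V'=w$ at such a time. Conditionally on $L$, the volume of the collision cylinder shows that the mean number of these crossings is
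\begin{equation}\label{eq:flux}
\eps^{d-1}\,|n\cdot(V-w)|\,M(w)\dd\sigma\dd n\dd w .
\end{equation}
Since $X$ moves with velocity $-V$, the crossing is a \emph{separation} if $n\cdot(V-w)>0$. Let $\Xi$ be the measure
\[
\big(n\cdot(v-w)\big)_+M(v)M(w)\dd x\dd n\dd v\dd w
\]
on the pairs $(x,v)$, $(x+\eps n,w)$, restricted to $x\in\mathfrak B\cap\Omega$, $x+\eps n\in\Omega$ and $|v|,|w|\leq R$. The separations in $\mathfrak B$ have the intensity $\eps^{d-1}\dd\sigma\dd\Xi$. The lines may also come within distance $\eps$ by a jump. By (L2), the mean number of such jumps in $\mathfrak B$, per unit time, is $\lesssim\eps^d$.

\subsection{The control of the recollisions}

The following estimate is the heart of the proof.

\begin{propo}[Control of the recollisions, without geometry]\label{pr:recoll}
Start two independent copies of $L$ from a pair distributed according to $\Xi$. Let $\mathcal M$ be the event that they meet again at a time $\sigma\in(0,1]$, and that both are in $\Omega\cap\mathfrak B$ at the first such time. Then
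\[
\int\mathbb P(\mathcal M)\dd\Xi\lesssim\eta^{1/4}.
\]
\end{propo}

We call the first meeting \emph{regular} if its time $\sigma$ is at least $\ell$, if neither line jumps or touches the wall during $[\sigma-\ell,\sigma]$, and if $|V\wedge V'|\geq\sqrt\eta$ at time $\sigma$. Otherwise we call it \emph{singular}. This splits $\mathcal M$ into $\mathcal M_{\rm reg}$ and $\mathcal M_{\rm sing}$, and Proposition \ref{pr:recoll} follows from the next two lemmas.

\begin{lemma}[Counting the singular meetings]\label{le:sing}
$\displaystyle\int\mathbb P(\mathcal M_{\rm sing})\dd\Xi\lesssim\eta^{1/4}$.
\end{lemma}

\begin{proof}
Consider two stationary lines. By the Markov property, $\eps^{d-1}\int\mathbb P(\mathcal M_{\rm sing})\dd\Xi$ is the mean number of separations in $\mathfrak B$, during $[0,1]$, which are followed by the event $\mathcal M_{\rm sing}$. Distinct separations are followed by distinct first meetings. It is therefore enough to count the singular meetings themselves, in $\Omega\cap\mathfrak B$ and during $[0,2]$, forgetting the separation which precedes them. Each of them is of one of the following kinds.
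\begin{itemize}
\item It is caused by a jump. The mean number of these is $\lesssim\eps^d$.
\item It is a crossing with $|V\wedge V'|<\sqrt\eta$. The function $|v\wedge w|^{-1/2}$ is locally integrable, so by \eqref{eq:flux} the mean number is $\lesssim\eps^{d-1}\eta^{1/4}$.
\item It is a crossing, and one of the lines has jumped or touched the wall during the preceding time $\ell$. This includes the meetings which occur less than $\ell$ after the separation, since two uniform motions cannot separate and meet again.
\end{itemize}
For the last kind, fix a time $\sigma$. The lines with $X_\sigma\in\Omega\cap\mathfrak B$ which jump during $[\sigma-\ell,\sigma]$ have a mass $\lesssim\ell$. If a line does not jump but touches the wall, then the segment of length $R\ell=\rho$ issued from $X_\sigma$ in the direction $V_\sigma$ is not contained in $\Omega$. These lines have a mass $\lesssim\lambda_\Omega(\rho)$. By \eqref{eq:flux}, the mean number of crossings of the last kind is $\lesssim\eps^{d-1}(\ell+\lambda_\Omega(\rho))$. We conclude by dividing by $\eps^{d-1}$.
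\end{proof}

\begin{lemma}[Changing the speed of a line]\label{le:reg}
$\displaystyle\int\mathbb P(\mathcal M_{\rm reg})\dd\Xi\lesssim\frac{\eps}{\ell^2\sqrt\eta}\lesssim\eta^{1/2}$.
\end{lemma}

\begin{proof}
We fix $x$, $n$ and the whole second line, whose position is denoted by $Y(\sigma)$. We bound $(n\cdot(v-w))_+$ by $2R$, and we integrate over the first line.

\emph{Step 1: the parameters of the line.} Suppose that the first line jumps $k$ times before the meeting. It is described by its initial velocity $v$ and, for each jump, by its time $\sigma_j$, its type among \eqref{eq:jumps}, and its parameters $(\omega_j,v_{*j})$. Let $p$ denote these data. Let $\gamma_p$ be the resulting position as a function of time, continued by the flow after the last jump. The law of $p$ is bounded by
\[
m_k(\mathrm dp)=M(v)\1_{|v|\leq R}\dd v\ \1_{0<\sigma_1<\dots<\sigma_k<2}\prod_{j=1}^kb_R(v_{j-1},v_{*j},\omega_j)M(v_{*j})\dd\sigma_j\dd\omega_j\dd v_{*j},
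\]
summed over the types, where $v_{j-1}$ is the velocity before the $j$-th jump. The mass of $m_k$ is at most $C(CR)^k/k!$. Let $\mathcal G_k$ be the set of $p$ for which there is a regular meeting with $Y$ at a time in $[\sigma_k,1]$. It suffices to show that $\sum_km_k(\mathcal G_k)\lesssim\eps/(\ell^2\sqrt\eta)$.

\emph{Step 2: the change of speed.} For $1\leq r\leq2$, let $\Theta_r$ multiply $v$ and all the $v_{*j}$ by $r$, and divide all the $\sigma_j$ by $r$. The billiard flow is homogeneous, the collision rule is linear in the velocities, and the displacements $\eps\omega_j$ are unchanged. Hence
\[
\gamma_{\Theta_rp}(\sigma)=\gamma_p(r\sigma).
\]
The curve is exactly the same, whatever the wall does to it. The Jacobian of $\Theta_r$ is $r^{d(k+1)-k}$. Each of the $k$ factors $b$ is multiplied by $r$, while the Gaussians and the cut-offs in velocity can only decrease. Therefore $m_k(\mathcal G_k)\leq2^{d(k+1)}m_k(\Theta_r^{-1}\mathcal G_k)$. Integrating in $r$, we obtain
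\begin{equation}\label{eq:scaling}
m_k(\mathcal G_k)\leq2^{d(k+1)}\int\big|\{r\in[1,2]\ :\ \Theta_rp\in\mathcal G_k\}\big|\ m_k(\mathrm dp).
\end{equation}

\emph{Step 3: few speeds lead to a meeting.} Fix $p$, and write $\gamma=\gamma_p$. Call \emph{pieces} of $\gamma$ in $[0,2]$, or of $Y$ in $[0,1]$, the maximal intervals without jump or reflection whose length is at least $\ell$. We number them in chronological order. There are at most $2/\ell$ pieces for each curve.

If $\Theta_rp\in\mathcal G_k$, there are times $\sigma$ and $\sigma'=r\sigma$ such that $|\gamma(\sigma')-Y(\sigma)|\leq\eps$. The time $\sigma'$ lies in a piece $i$ of $\gamma$, and $\sigma$ lies in a piece $j$ of $Y$, each at least $\ell$ after the beginning of its piece. Thus $\sigma\geq\ell\max(i,j)/2$. The constant velocities on these two pieces satisfy $|\dot\gamma|,|\dot Y|\leq R$ and $|\dot\gamma\wedge\dot Y|\geq\sqrt\eta/2$.

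Two such couples $(\sigma',\sigma)$ with the same $(i,j)$ differ by increments such that $|\dot\gamma\,\Delta\sigma'-\dot Y\Delta\sigma|\leq2\eps$. Taking the exterior product with $\dot Y$, and then with $\dot\gamma$, we get $|\Delta\sigma'|+|\Delta\sigma|\leq8\eps R/\sqrt\eta$. The values of $r=\sigma'/\sigma$ which correspond to $(i,j)$ thus lie in an interval of length $C\eps R/(\sqrt\eta\,\ell\max(i,j))$. Consequently
\[
\big|\{r\in[1,2]\ :\ \Theta_rp\in\mathcal G_k\}\big|\leq\frac{C\eps R}{\ell\sqrt\eta}\sum_{i,j\leq2/\ell}\frac1{\max(i,j)}\leq\frac{C\eps R}{\ell^2\sqrt\eta}.
\]
We insert this in \eqref{eq:scaling}, and use $\sum_k2^{d(k+1)}(CR)^k/k!\lesssim1$. The last inequality of the lemma follows from $\eps/\ell^2=R^2\eps/\rho^2\leq R^2\eta$.
\end{proof}

\subsection{The end of the proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
We have $|F_s-f^{\otimes s}|\leq M^{\otimes s}u_s$. The roots with a speed larger than $R$ contribute $\lesssim e^{-\beta R^2/4}$. For the others, we integrate \eqref{eq:compare} against $m^{\otimes s}$ on $\prod_i(B_i\times\R^d)$, and we estimate each term with (L1) and (L2).

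\emph{The initial term} is $\lesssim\eps$.

\emph{The source term} is $\lesssim\int_0^T\int_{\mathfrak B\times\R^d}W\dd m\dd t$. We have $M/\bar f\leq Ce^{\beta R^2/2}$ for $|v|\leq R$. By Proposition \ref{pr:reg}, this term is $\lesssim e^{\beta R^2/2}\eta^{c_1}+e^{-\beta R^2/4}$ for some $c_1=c_1(d,A,\beta)>0$.

\emph{Leaving $\mathfrak B$} requires a line with at least $R/\eps\geq R^2$ jumps. The jump rate is at most $CR$, so this event contributes $\lesssim e^{-R^2}$.

\emph{A meeting of two lines issued from different roots} contributes $\lesssim\eps^{d-1}$. This follows from \eqref{eq:flux}, from the bound on the meetings caused by a jump, and from the volume $C\eps^d$ of the initial overlaps.

\emph{Two lines issued from the same root} part at a branching. The intensity of the branching particle is $\lesssim m$. Hence, for either sign, the intensity of the pair of offspring is $\lesssim\dd\sigma\dd\Xi$. For the sign $-$ take $n=-\omega$. For the sign $+$ take $n=\omega$, and change the variables $(v,v_*)$ to $(v',v_*')$. If these two lines cause the failure, the event $\mathcal M$ occurs for them. By Proposition \ref{pr:recoll}, they contribute $\lesssim\eta^{1/4}$.

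With $c_0=c_1/\beta$, every term is bounded by a positive power of $\eta$ which does not depend on $s$. Theorem \ref{th:main} is proved.
\end{proof}

\section{The boundary conditions produced by a rough wall}

\subsection{The reduction to a single particle}

We now let the container vary. We denote by $\Phi^n$ the billiard flow of $\Omega_n$.

\begin{defin}[Convergence of containers]\label{de:conv}
The containers $\Omega_n$ \emph{converge} to a Knudsen process $Z$ in $\Omega$ if $\1_{\Omega_n}\to\1_\Omega$ in $L^1_{\rm loc}$, if \eqref{eq:tight} holds, and if
\begin{equation}\label{eq:fdd}
\int_{\Omega_n\times\R^d}\prod_{j=0}^k\varphi_j\big(\Phi^n_{-\sigma_j}z\big)\dd z\ \longrightarrow\ \int_{\Omega\times\R^d}\E_z\prod_{j=0}^k\varphi_j(Z_{\sigma_j})\dd z
\end{equation}
for all times $0=\sigma_0\leq\dots\leq\sigma_k$ and all $\varphi_j\in C_c(\R^{2d})$.
\end{defin}

\begin{theor}[One particle determines the boundary condition]\label{th:limit}
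Assume that $\Omega_n$ converges to $Z$, and let $\eps_n\to0$ be any sequence. Let $f_0$ satisfy \eqref{eq:data} and vanish for large $|x|$. Consider the gas of spheres of diameter $\eps_n$ in $\Omega_n$, with the initial density $f_0\1_{\Omega_n}$. Let $f$ be the solution of the Boltzmann equation \eqref{eq:B} along $Z$. Then, for every $t\in[0,T]$ and every $s$, $F_s(t)$ converges weakly-$*$ to $f(t)^{\otimes s}$. Moreover, for every $\varphi\in C_c(\R^{2d})$,
\[
\eps_n^{d-1}\sum_{i=1}^N\varphi\big(z_i(t)\big)\longrightarrow\int f(t)\,\varphi\dd z\qquad\text{in probability.}
\]
\end{theor}

\begin{proof}
Let $f_n$ be the solution in $\Omega_n$. By \eqref{eq:tight} we have $\lambda_{\Omega_n}(\eps_n^{1/4})\to0$. Theorem \ref{th:main} then shows that $F_s(t)-f_n(t)^{\otimes s}\to0$ in $L^1_{\rm loc}$. It remains to identify the weak limit of $f_n(t)$.

Extract a subsequence such that $f_n$ converges weakly-$*$ to some $g$, with $0\leq g\leq\bar f$. By Proposition \ref{pr:reg} and a further extraction, $\nu_{f_n}(\tau)\to\nu_g(\tau)$ and $Q^+(f_n)(\tau)\to Q^+(g)(\tau)$ in $L^1_{\rm loc}(\R^{2d})$, for almost every $\tau$.

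Integrate the equation \eqref{eq:B} for $f_n$ against $\varphi\in C_c$, and expand the exponentials. The speeds are bounded on the support of $\varphi$, so the series converges uniformly in $n$. Each term is a time integral of expressions like the left-hand side of \eqref{eq:fdd}, in which the $\varphi_j$ are replaced by $f_0$, $\nu_{f_n}$ or $Q^+(f_n)$. These functions are locally bounded and converge in $L^1_{\rm loc}$. Both $\Phi^n$ and $Z$ preserve the Lebesgue measure, so we may approximate them by fixed functions of $C_c$, and apply \eqref{eq:fdd}.

Thus $f_n(t)$ converges weakly to $(\mathcal Tg)(t)$ for every $t$, where $\mathcal T$ is the map of Proposition \ref{pr:exist} for the process $Z$. Hence $g=\mathcal Tg$, that is $g=f$, and the whole sequence converges. The last assertion follows from the cases $s=1,2$, which give the mean and the variance of the sum.
\end{proof}

\begin{remar}
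The limit need not be Markov. For a periodic array of spherical obstacles whose radius tends to zero, with a fixed mean free path, \eqref{eq:fdd} is the theorem of Marklof and Str\"ombergsson \cite{MS}, and $\lambda(\rho)\leq C\rho$. Theorem \ref{th:limit} then derives a nonlinear Boltzmann equation with memory for a gas in a crystal, for any ratio between the sizes of the obstacles and of the molecules.
\end{remar}

\subsection{The half-space with a rough wall}

Let $H=\{x\cdot e_1>0\}$ and $\Sp_\pm=\{\theta\in\Sp^{d-1}:\pm\theta\cdot e_1>0\}$. Let $\pi=|\theta\cdot e_1|\dd y\dd\theta$ be the flux measure on $\partial H\times\Sp_-$. A \emph{wall of depth $\delta$} is a container which contains $H$ and is contained in $\{x\cdot e_1>-\delta\}$. A ray which leaves $H$ at $(y,\theta)$ comes back at a point $y'$, with a direction $\theta'\in\Sp_+$, after travelling a length $l\in[0,\infty]$.

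A \emph{reflection law} is a probability kernel $K(y,\theta;\mathrm d\theta')$ from $\partial H\times\Sp_-$ to $\Sp_+$, such that the measure $\pi K$ is invariant under $(y,\theta,\theta')\mapsto(y,-\theta',-\theta)$. This is the usual reciprocity condition. The associated Knudsen process is the backward free flight, reflected at random according to $K$ with unchanged speed. For this process, \eqref{eq:B} is the Boltzmann equation in $H$ with the boundary condition
\begin{equation}\label{eq:bc}
f(t,y,r\theta)=\int_{\Sp_+}f(t,y,-r\theta')\,K(y,-\theta;\mathrm d\theta'),\qquad y\in\partial H,\quad\theta\in\Sp_+,\quad r>0 .
\end{equation}

\begin{theor}[Lanford's theorem in the half-space with a rough wall]\label{th:half}
Let $\Omega_n$ be walls of depths $\delta_n\to0$.
\begin{enumerate}
\item Along a subsequence, the law of $(y,\theta,\theta')$ under $\pi$ converges weakly, locally in $y$, to $\pi K$ for some reflection law $K$.
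\item Along such a subsequence, $\Omega_n$ converges to the Knudsen process of $K$. Hence, for any $\eps_n\to0$, the gas converges on $[0,T]$ to the solution of the Boltzmann equation with the boundary condition \eqref{eq:bc}, in the sense of Theorem \ref{th:limit}.
\item If $\Omega_n=\delta_n\Omega_*$, where $\Omega_*$ is a wall which is periodic in the $d-1$ tangential directions, then the whole sequence converges. The kernel $K$ does not depend on $y$. It is the law of $\theta'$ for the wall $\Omega_*$, when the entrance point is uniform in one period.
\end{enumerate}
\end{theor}

\begin{remar}
Taking $\delta_n=\eps_n$ in the last point covers a wall lined with fixed spheres identical to the molecules of the gas. In the plane, every reflection law is a limit of mirrors of vanishing depth \cite{ABS}, so nothing more can be said about $K$ in general.
\end{remar}

\begin{proof}
Associate with $(y,\theta,a)$, $0<a<l$, the position and the direction of the ray after a length $a$. This map is injective, it sends $\pi\otimes\mathrm da$ to the Liouville measure, and its values lie in a layer of thickness $\delta_n$. Therefore, for $L\geq1$,
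\begin{equation}\label{eq:length}
\int_{|y|\leq L}\min(l,1)\dd\pi\leq CL^{d-1}\delta_n .
\end{equation}
So $l\to0$ and $|y'-y|\leq l\to0$ in measure, locally in $y$. The map $(y,\theta)\mapsto(y',-\theta')$ is an involution which preserves $\pi$ on $\{l<\infty\}$. It follows that the laws of $(y,\theta,\theta')$ are locally tight, and that their limits have the required marginal and symmetry. This proves the first point.

For the second point, \eqref{eq:tight} holds because $\lambda_{\Omega_n}(\rho)\leq C(\rho+\delta_n)$. In \eqref{eq:fdd}, we may neglect the initial points outside $H$, and the rays which never leave $H$ give the same contribution to both sides. We describe the other ones by their entrance $(y,\theta)$ in the wall, their initial distance $a$ to $y$, and their speed $r$, so that $\mathrm dz=r^{d-1}\dd r\dd a\dd\pi$. After the length $a+l$, such a ray leaves $y'$ in the direction $\theta'$, and it never meets the wall again. By \eqref{eq:length} and the continuity of the $\varphi_j$, we may replace $(y',l)$ by $(y,0)$. After integration in $(a,r)$, what remains is a bounded continuous function of $(y,\theta,\theta')$, with bounded support in $y$. This proves \eqref{eq:fdd}.

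In the periodic case, $\theta'$ is a fixed periodic function of $(y/\delta_n,\theta)$. The last point follows from the weak convergence of periodic functions to their mean.
\end{proof}

\subsection{The cosine law and Maxwell's boundary condition}

The \emph{cosine law} draws $\theta'$ with a density proportional to $\theta'\cdot e_1$, independently of $\theta$. For $\alpha\in[0,1]$, we call \emph{Maxwell's law} the mixture of the cosine law, with weight $\alpha$, and of the specular reflection, with weight $1-\alpha$. At a curved wall, $e_1$ is replaced by the inner normal.

\begin{theor}[Diffuse reflection from specular walls]\label{th:maxwell}
Let $d\geq2$ and $\alpha\in[0,1]$. Let $\Omega$ be a half-space or a smooth bounded domain. There are containers $\Omega_n$, which coincide with $\Omega$ outside shrinking neighbourhoods of $\partial\Omega$, and which converge to the Knudsen process with Maxwell's law on $\partial\Omega$. Hence, for any $\eps_n\to0$, the deterministic gas in $\Omega_n$ converges on $[0,T]$ to the solution of the Boltzmann equation in $\Omega$ with Maxwell's boundary condition.
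\end{theor}

Let $\mathcal K$ be the weak closure of the set of the reflection laws of periodic walls, as given by Theorem \ref{th:half}. The next lemma allows us to use these random laws as building blocks. It is proved in Appendix \ref{ap:glue}.

\begin{lemma}[Replacement of random faces by mirrors]\label{le:glue}
Let $U$ be a container in $\R^d$ or in $\mathbb T^{d-1}\times\R$. Let $\Gamma\subset\partial U$ be a finite union of bounded flat faces. Assume that each face has the interior of $U^c$ on one side, and carries a law of $\mathcal K$. Let $Z$ be the Knudsen process which follows these laws on $\Gamma$, and is specular elsewhere. Assume that, for almost every starting point, $Z$ almost surely does not hit the same point of $\Gamma$ twice. Then $Z$ is the limit of containers which coincide with $U$ outside shrinking neighbourhoods of $\Gamma$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:maxwell}]
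We describe the directions of $\Sp_\pm$ by their tangential part $w$, which lies in the unit ball of $\R^{d-1}$. The measure $|\theta\cdot e_1|\dd\theta$ becomes $\mathrm dw$. A law of $\mathcal K$ becomes a Markov operator which preserves the uniform probability on the ball. The specular law is the identity $\mathrm I$, and the cosine law is the projection $\Pi$ on the constants.

We have $\mathrm I\in\mathcal K$. The set $\mathcal K$ is convex, by Lemma \ref{le:glue} applied to a flat floor of $\mathbb T^{d-1}\times\R$ which is divided in two faces.

\emph{Step 1: an ergodic law.} Cover a flat floor by overlapping balls, centred at the points of a lattice of this floor. Let $K_0\in\mathcal K$ be the corresponding law. A parallel beam becomes strictly divergent after reflections on spheres \cite{Sin}. So, for almost every $(y,\theta)$, the map $y\mapsto\theta'$ is a local diffeomorphism, and $K_0(w,\cdot)$ has a density.

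The rays which are reflected once, close to the top of a ball, show that this density is positive in a neighbourhood of the diagonal. If $\varphi\in L^2$ and $K_0\varphi=\varphi$, then $\iint|\varphi(w)-\varphi(w')|^2K_0(w,\mathrm dw')\dd w=0$. Hence $\varphi$ is locally constant, and thus constant. By the mean ergodic theorem,
\[
A_p=\sum_{j\geq1}p(1-p)^{j-1}K_0^j\ \longrightarrow\ \Pi\qquad\text{as }p\to0 .
\]

\emph{Step 2: a cavity.} Fix $p\in(0,1)$ and $K_1\in\mathcal K$. In $\mathbb T^{d-1}\times\R$, place a floor with the law $K_0$ at depth $D$. Place a plate of thickness $h$ just below the level $0$, pierced by a cubic hole of area $p$. The upper face of the plate carries the law $K_1$, and its other faces are specular. The upper face is hit at most once. The floor is almost surely never hit twice at the same point, since $K_0$ has a density. By Lemma \ref{le:glue}, the reflection law of the whole device belongs to $\mathcal K$. We let $h\to0$.

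A ray which enters the hole at $(y_0,w_0)$ now comes back to the level $0$ at the points
\[
y_j=y_{j-1}+D\big(\tau(w_{j-1})+\tau(w_j)\big),\qquad \tau(w)=w/\sqrt{1-|w|^2},
\]
where $(w_j)$ is the Markov chain of $K_0$. It escapes at the first $j\geq1$ for which $y_j$ is in the hole. The vector $(w_0,\dots,w_k)$ has a density, and $\tau$ is a diffeomorphism. In a nontrivial character of $(y_1,\dots,y_k)$, the last variable $y_j$ which occurs contributes a phase $D\,\xi\cdot\tau(w_j)$, with $\xi\neq0$. By the Riemann--Lebesgue lemma, as $D\to\infty$, the points $y_1,\dots,y_k$ become independent, uniform on the torus, and independent of the $w_j$. The law of the escaping direction thus tends to $A_p$. We have shown that
\[
K_1\in\mathcal K\quad\Longrightarrow\quad(1-p)K_1+pA_p\in\mathcal K .
\]

\emph{Step 3: the half-space.} Iterating this implication from $K_1=\mathrm I$, we get $A_p\in\mathcal K$ in the limit. (Covering the remaining flat part by ever smaller devices is an idea of the optical constructions in \cite{Pla}.) Letting $p\to0$ gives $\Pi\in\mathcal K$. By convexity, Maxwell's law belongs to $\mathcal K$. Theorem \ref{th:half} concludes the case of the half-space.

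\emph{Step 4: bounded domains.} Let $U$ be a bounded polyhedron with Maxwell's law on its faces. By unfolding, the specular paths issued from a given point reach another given point, or come back to it, for only countably many initial directions. The direction has a density after each diffuse reflection. The first point of impact and its direction also have a joint density. So the same point is almost surely not hit twice, and Lemma \ref{le:glue} applies to $U$.

A smooth bounded domain $\Omega$ is the limit of polyhedra whose normals converge uniformly. In a finite time, its Knudsen process has almost surely finitely many contacts with the wall, all transversal, because it preserves the Lebesgue measure and $\partial\Omega$ has finite area. If we use the same random choices at the successive reflections, the paths in the polyhedra therefore converge to the path in $\Omega$. A diagonal extraction, as at the end of Appendix \ref{ap:glue}, gives the containers $\Omega_n$. The statement on the gas is then Theorem \ref{th:limit}.
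\end{proof}

\appendix

\section{The proof of the regularity of the collision operator}\label{ap:reg}

\begin{lemma}[Velocity averages in an arbitrary container]\label{le:average}
Let $f$ be the solution in a container $\Omega$. For $|\psi|\leq1$, let $a_\psi(t,x)=\int f\psi\dd v$. For every unit ball $B$, every $\rho\in(0,1]$, and every $h\in\R^{1+d}$ with $|h|\leq1$,
\[
\|a_\psi(\cdot+h)-a_\psi\|_{L^2(\R\times B)}\leq C\vartheta^c,\qquad\vartheta=\lambda_\Omega(\rho)+\rho+|h|/\rho .
\]
\end{lemma}

\begin{proof}
We may assume that $\vartheta\leq1$. Let $L\geq1$, and let $g$ be the restriction of $f$ to $|v|\leq L$ and to the doubled ball $2B$. Since $f\leq M$, replacing $f$ by $g$ costs $C/L$. Set $\ell=\rho/L$ and
\[
g^\flat(t,x,v)=\frac1\ell\int_0^\ell g(t+\sigma,x+\sigma v,v)\dd\sigma .
\]
If a segment of free flight of duration $\sigma\leq\ell$ stays in $[0,T]\times(\Omega\cap2B)$, then $g$ changes along it by at most $C\rho\,(1+|v|)M(v)$, by the equation. Consider the other segments which have an endpoint in that set. For each speed, they have a measure at most $C(\lambda_\Omega(\rho)+\rho)$ in $(t,x,v/|v|)$. Hence $\|g-g^\flat\|_2^2\leq C\vartheta$, and the velocity average of $g-g^\flat$ has a squared norm at most $CL^d\vartheta$.

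Let $\zeta=(\zeta_0,\zeta')$ be the Fourier variable of $(t,x)$. The transform of $g^\flat$ is that of $g$ times a multiplier $q$, with $|q|\leq\min\big(1,2/(\ell|\zeta_0+\zeta'\cdot v|)\big)$. Distinguishing whether $|\zeta'|\geq|\zeta|/(4L)$ or not, we find
\[
\int_{|v|\leq L}|q|^2\dd v\leq\frac{CL^d}{\ell|\zeta|}.
\]
Moreover $|e^{ih\cdot\zeta}-1|^2\leq2|h||\zeta|$. By the Cauchy--Schwarz inequality and Plancherel's formula, the increment of the velocity average of $g^\flat$ has a squared norm at most $CL^d|h|/\ell\leq CL^{d+1}\vartheta$. We choose $L=\vartheta^{-1/(d+3)}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:reg}]
Let $\mathcal Rf(t,x,\omega,p)$ be the integral of $f(t,x,\cdot)$ over the hyperplane $\{v\cdot\omega=p\}$. It is bounded by $Ce^{-\beta p^2/2}$. Decomposing $v_*-v$ along $\omega$ and $\omega^\perp$, we obtain
\begin{equation}\label{eq:radon}
\begin{aligned}
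Q^\eps(f)(x,v)={}&\int\mathrm d\omega\int_0^\infty r\,f(x,v+r\omega)\,\mathcal Rf(x+\eps\omega,\omega,v\cdot\omega)\dd r\\
&-f(x,v)\int\mathrm d\omega\int(p-v\cdot\omega)_+\,\mathcal Rf(x-\eps\omega,\omega,p)\dd p .
\end{aligned}
\end{equation}
The Fourier transform of $\mathcal Rf$ in $p$, at the frequency $k$, is the average $a_{k\omega}$ of $f$ against $e^{-ik\omega\cdot v}$. By Plancherel's formula in $v$, for all $(t,x)$ and all $\Lambda\geq1$,
\begin{equation}\label{eq:high}
\int\mathrm d\omega\int_{|k|>\Lambda}|a_{k\omega}|^2\dd k\leq2\Lambda^{1-d}\int_{\R^d}|a_\xi|^2\dd\xi\leq C\Lambda^{1-d}.
\end{equation}

\emph{First point.} Let $\Delta_\pm=\mathcal Rf(t,x\pm\eps\omega,\omega,p)-\mathcal Rf(t,x,\omega,p)$, and let $\vartheta=\lambda_\Omega(\rho)+\rho+\eps/\rho$. For $|k|\leq\Lambda$ we use Lemma \ref{le:average}. For $|k|>\Lambda$ we use \eqref{eq:high}, after integrating in $x$ over $2B$. This gives
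\[
\|\Delta_\pm\|^2_{L^2([0,T]\times B\times\Sp^{d-1}\times\R)}\leq C\Lambda\vartheta^{2c}+C\Lambda^{1-d},
\]
which is a positive power of $\vartheta$ for $\Lambda=\vartheta^{-c}$. By \eqref{eq:radon} and $f\leq M$,
\[
\int|Q^\eps(f)-Q(f)|\dd v\leq C\int(1+|p|)\big(|\Delta_+|+|\Delta_-|\big)\dd\omega\dd p .
\]
We conclude by H\"older's inequality, using $|\Delta_\pm|\leq C|\Delta_\pm|^{1/2}e^{-\beta p^2/4}$.

\emph{Second point.} By Lemma \ref{le:average}, \eqref{eq:tight} and the Riesz--Kolmogorov criterion, every velocity average of $f_n$ converges strongly in $L^2_{\rm loc}$. With \eqref{eq:high}, this shows that $\mathcal Rf_n\to\mathcal Rf$ in $L^2$, locally in $(t,x)$. Hence $\nu_{f_n}\to\nu_f$, and we may replace $\mathcal Rf_n$ by $\mathcal Rf$ in the formula \eqref{eq:radon} for $Q^+(f_n)$. The remaining difference is
\[
\int(f_n-f)(t,x,v')\,G(t,x,v,v')\dd v',\qquad G=|v'-v|^{2-d}\,\mathcal Rf(t,x,\omega,v\cdot\omega),\quad\omega=\frac{v'-v}{|v'-v|}.
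\]
The function $G\,M(v')$ is integrable, locally in $(t,x,v)$. We approximate $G$, in the corresponding norm, by finite sums of bounded products $\chi(t,x,v)\psi(v')$. The convergence of the velocity averages then concludes the proof.
\end{proof}

\section{The proof of the replacement of random faces by mirrors}\label{ap:glue}

\begin{proof}[Proof of Lemma \ref{le:glue}]
The laws of $\mathcal K$ preserve the flux measure. So $Z$ preserves the Lebesgue measure, and has finitely many reflections in a finite time. Fix finitely many integrals of the form \eqref{eq:fdd}, and fix $\delta>0$. We measure the mass of a set of trajectories with the initial weights $|\varphi_0|\dd z$.

Choose finitely many disjoint closed cubes in the interior of the faces, and call them \emph{patches}. We kill a trajectory when it visits a patch for the second time, or when it hits $\Gamma$ outside the patches. By the assumption on $Z$, if the patches are small and cover most of $\Gamma$, the mass killed before the last observation time is less than $\delta$.

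We now replace the patches one after the other, keeping this killing rule. Behind the current patch we dig a pit with flat sides, whose bottom is a piece of a periodic wall. The law of the patch belongs to $\mathcal K$. We can therefore choose a sequence of such walls, of vanishing depths, which converges to this law in the sense of Theorem \ref{th:half}. By \eqref{eq:length}, the time spent in the pit tends to zero in measure. The trajectories which touch its sides, or which are observed inside it, thus have a vanishing mass. All the intermediate processes preserve the Lebesgue measure.

The surviving trajectories which avoid the patch are not affected by the replacement. The others visit it exactly once. Let $\zeta$ and $\zeta'$ denote their time, position and velocity at the entrance and at the exit. We sort these trajectories according to the set of patches visited earlier, and according to the number of observation times which precede the visit. Up to $o(1)$, their contribution is then a finite sum of terms
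\[
\int\chi_-(\zeta)\,\chi_+(\zeta')\dd P(\zeta,\zeta').
\]
Here $P$ is the joint law of the entrance and of the exit, when $\zeta$ is distributed according to the flux measure. The function $\chi_-$ is the weighted density of the arriving trajectories with respect to that measure. It has a bounded support, and it is bounded by invariance. The function $\chi_+$ is the expectation over the future, and it is bounded too. Neither of them depends on the pit.

Both marginals of $P$ are the flux measure, and $P$ converges weakly to the joint law given by the random reflection. Approximating $\chi_\pm$ by continuous functions in $L^1_{\rm loc}$, we see that each term converges to its value for the random patch. Each replacement thus changes our integrals, and the surviving mass, as little as we please.

After the last replacement, the surviving trajectories are those of a specular billiard, and the killed mass is less than $2\delta$. The integrals \eqref{eq:fdd} of this billiard therefore differ from those of $Z$ by $O(\delta)$.

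We conclude by a diagonal extraction. The containers so obtained coincide with $U$ outside shrinking neighbourhoods of $\Gamma$, so they satisfy \eqref{eq:tight}. This makes the integrals \eqref{eq:fdd} asymptotically equicontinuous in the times $\sigma_j$. It is thus enough to treat rational times and a countable dense set of test functions.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ale} R. K. Alexander, \emph{The infinite hard sphere system}, Ph.D. thesis, University of California, Berkeley, 1975.
\bibitem{ABS} O. Angel, K. Burdzy, S. Sheffield, Deterministic approximations of random reflectors, \emph{Trans. Amer. Math. Soc.} 365 (2013).
\bibitem{Bab} H. Babovsky, Derivation of stochastic reflection laws from specular reflection, \emph{Transport Theory Statist. Phys.} 16 (1987).
\bibitem{BGSS} T. Bodineau, I. Gallagher, L. Saint-Raymond, S. Simonella, Derivation of the Boltzmann equation from hard-sphere dynamics (after Y. Deng, Z. Hani, and X. Ma), S\'eminaire Bourbaki 1247, arXiv:2602.04407.
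\bibitem{BD} F. Bouchut, L. Desvillettes, A proof of the smoothing properties of the positive part of Boltzmann's kernel, \emph{Rev. Mat. Iberoamericana} 14 (1998).
\bibitem{CIP} C. Cercignani, R. Illner, M. Pulvirenti, \emph{The Mathematical Theory of Dilute Gases}, Springer, 1994.
\bibitem{CFS} I. P. Cornfeld, S. V. Fomin, Ya. G. Sinai, \emph{Ergodic Theory}, Springer, 1982.
\bibitem{DHM} Y. Deng, Z. Hani, X. Ma, Long time derivation of the Boltzmann equation from hard sphere dynamics, arXiv:2408.07818.
\bibitem{DJW} Y. Deng, N. Jiang, Y. Wu, Long time derivation of the Boltzmann equation from dynamics of short-range potentials, arXiv:2611.20208.
\bibitem{Dol} T. Dolmaire, About Lanford's theorem in the half-space with specular reflection, arXiv:2102.05513.
\bibitem{Fer} R. Feres, Random walks derived from billiards, in \emph{Dynamics, Ergodic Theory, and Geometry}, MSRI Publ. 54, 2007.
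\bibitem{GSRT} I. Gallagher, L. Saint-Raymond, B. Texier, \emph{From Newton to Boltzmann: Hard Spheres and Short-range Potentials}, EMS, 2013; arXiv:1208.5753.
\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame, R. Sentis, Regularity of the moments of the solution of a transport equation, \emph{J. Funct. Anal.} 76 (1988).
\bibitem{IP} R. Illner, M. Pulvirenti, A derivation of the BBGKY-hierarchy for hard sphere particle systems, \emph{Transport Theory Statist. Phys.} 16 (1987).
\bibitem{KS} S. Kaniel, M. Shinbrot, The Boltzmann equation I: uniqueness and local existence, \emph{Comm. Math. Phys.} 58 (1978).
\bibitem{Lan} O. E. Lanford, Time evolution of large classical systems, Lecture Notes in Physics 38, Springer, 1975.
\bibitem{LeB} C. Le Bihan, Boltzmann--Grad limit of a hard sphere system in a box with diffusive boundary conditions, arXiv:2104.04354.
\bibitem{Lio} P.-L. Lions, Compactness in Boltzmann's equation via Fourier integral operators and applications I, \emph{J. Math. Kyoto Univ.} 34 (1994).
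\bibitem{MS} J. Marklof, A. Str\"ombergsson, The Boltzmann--Grad limit of the periodic Lorentz gas, \emph{Ann. of Math.} 174 (2011).
\bibitem{Max} J. C. Maxwell, On stresses in rarified gases arising from inequalities of temperature, \emph{Phil. Trans. Roy. Soc. London} 170 (1879), Appendix.
\bibitem{Pla} A. Plakhov, \emph{Exterior Billiards}, Springer, 2012.
\bibitem{Qi} C. Qi, Boltzmann equation and hard sphere gas with singular initial data: well-posedness, kinetic limit, and weak stability, arXiv:2610.31570.
\bibitem{Sim} S. Simonella, Evolution of correlation functions in the hard sphere dynamics, \emph{J. Stat. Phys.} 155 (2014).
\bibitem{Sin} Ya. G. Sinai, Dynamical systems with elastic reflections, \emph{Russian Math. Surveys} 25 (1970).
\bibitem{Spo} H. Spohn, \emph{Large Scale Dynamics of Interacting Particles}, Springer, 1991.
\end{thebibliography}

\end{document}
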